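# Controllability of the incompressible Euler equations via forces of arbitrarily small total size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an ideal incompressible fluid in a smooth bounded domain or on a torus, in dimension two or three. We prove that any smooth flow can be steered exactly to any other smooth flow with the same energy and momenta by a force that is arbitrarily small in $L^1_tL^2_x$. The solution remains smooth throughout. For planar domains this proves, in this norm, a conjecture of Shnirelman, who treated parallel and circular flows. The proof stores the energy of the fluid in a high-frequency wave. A small-time limit retains the cubic energy flux of the wave and suppresses its quadratic stress, and a saturation argument then moves and reorients the wave at no cost. As consequences, arbitrarily small forces produce global smooth solutions in three dimensions, and every first integral that is Lipschitz in the energy norm is a function of energy and momenta.

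## 1. Introduction

### 1.1. The system and the question of small forces

The Euler equations describe an inviscid fluid of constant density. Let $d\in\{2,3\}$, and let $M$ be either a bounded connected open subset of $\mathbb R^d$ with smooth boundary or the torus $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$. Under an external force $f$, the velocity $u$ and the pressure $p$ satisfy

$$
\partial_tu+u\cdot\nabla u+\nabla p=f,\qquad \operatorname{div}u=0,\qquad u\cdot n|_{\partial M}=0. \tag{1.1}
$$

Let $H$ be the space of square-integrable, divergence-free fields tangent to $\partial M$. On the torus we also require zero mean. We write $\|\cdot\|$ for the $L^2$ norm and $Su$ for the symmetric part of $\nabla u$. The rigid motions compatible with $M$ form the finite-dimensional space

$$
H_r=\{X\in H: SX=0\},
$$

and $P$ denotes the orthogonal projection onto it. For a planar domain, $H_r=\{0\}$ unless $M$ is a disk or a circular annulus.

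Testing (1.1) by $u$ and by $X\in H_r$ gives

$$
\frac12\frac{d}{dt}\|u\|^2=(f,u),\qquad \frac{d}{dt}(u,X)=(f,X). \tag{1.2}
$$

Thus the energy $\|u\|^2$ and the momenta $Pu$ change little when $\int\|f\|\,dt$ is small. The unforced equations also conserve circulations, the distribution of vorticity when $d=2$, and helicity when $d=3$. None of these is continuous in the energy norm.

On a fixed time interval, a small force has a small effect. Indeed, if $v$ is a smooth unforced solution with $v(0)=u(0)$, then

$$
\|u(t)-v(t)\|\le \exp\Big(\int_0^t\|Sv\|_{L^\infty}\,ds\Big)\int_0^t\|f\|\,ds .
$$

This estimate gives no information over long times, which leads to the following question.

> *Are energy and momenta the only obstructions to joining two flows by an arbitrarily small force?*

### 1.2. Small forces and the main result

Throughout the paper, smooth means smooth up to the boundary.

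**Theorem 1.1.** *Let $u_0,u_1\in H$ be smooth, with $\|u_0\|=\|u_1\|$ and $Pu_0=Pu_1$. For every $\varepsilon>0$ there exist $T>0$, a smooth force $f$, and a smooth solution $u$ of (1.1) on $[0,T]$ such that*

$$
u(0)=u_0,\qquad u(T)=u_1,\qquad \int_0^T\|f(t)\|\,dt<\varepsilon .
$$

*For arbitrary smooth $u_0,u_1\in H$, the infimum of $\int_0^T\|f\|\,dt$ over all such transfers equals*

$$
\Big(\|Pu_0-Pu_1\|^2+\big(\|u_0-Pu_0\|-\|u_1-Pu_1\|\big)^2\Big)^{1/2}. \tag{1.3}
$$

**Remark 1.2.** The states need not be steady, and $M$ may have any topology. When $d=3$, we do not assume that the unforced solution starting from $u_0$ is global.

**Remark 1.3.** The force is small only in $L^1_tL^2_x$, the norm that appears in the estimates above. We do not bound $T$ or $\sup_t\|f(t)\|$.

### 1.3. Relation with earlier work

The question is due to Shnirelman [Shn99]. He showed that two parallel flows in a periodic strip with the same energy and momentum can be joined by an arbitrarily small force, and indicated the analogue for circular flows in a disk. He conjectured that equality of energies suffices in a general planar domain. The states he treated are steady and depend on one variable. To our knowledge, no result was available for general states, for general domains, or in three dimensions. The case $d=2$ of Proposition 6.2 is the periodic version of his theorem. We claim no novelty for that statement, and prove it in the form we need.

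Most controllability results for (1.1) restrict the form of the control and allow it to be large. This is the case for the boundary controls of Coron [Cor96] and Glass [Gla00], and for the finite-dimensional forces of Agrachev and Sarychev [AS06] and Nersisyan [Ner10]. The scaling and saturation approach to the latter problem is developed in [GHHM18].

A related approach appears in the work of Hernández-Santamaría, Majumdar and Wu-Zhang [HMW26] on the Cahn–Hilliard–Navier–Stokes system. They use profiles without self-advection, scaled so that selected nonlinear terms produce a finite displacement in a short time. Transport then generates the missing directions, and repeated returns to a fixed set give a global solution. The small-time limit in Lemma 7.2 adapts their scaling. Since our force must be small, we cannot use large amplitudes, and we use a large third moment in their place.

Several other ingredients are classical. The amplification of a tilted wave by shear is the Orr mechanism [Orr07]; see also [LH91]. Oscillations of large amplitude are studied in [DM87, Che06], and the amplification of small high-frequency layers is central to the forced blow-up construction of [CM23]. The description of a mean flow by a Reynolds stress comes from convex integration [DS10], and the decomposition into rank-one tensors goes back to Nash [Nas54]. Convex integration produces errors that are divergences of small tensors. Such errors need not be small in $L^1_tL^2_x$, so that method does not give Theorem 1.1.

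### 1.4. Main ideas and difficulties

We work with fields $U(x)+W(x,\lambda\phi(x))$, where $\lambda$ is large, $W$ has zero mean in its second variable, and $W\cdot\nabla\phi=0$. The last condition removes the self-advection of order $\lambda$. Write $\langle\cdot\rangle$ for the mean in the fast variable. The intensity $\rho=\langle|W|^2\rangle$, the stress $R=\langle W\otimes W\rangle$ and the flux $q=\langle|W|^2W\rangle$ formally satisfy

$$
\partial_tU+\operatorname{div}(U\otimes U+R)+\nabla p=0,\qquad
\partial_t\rho+U\cdot\nabla\rho+2R:\nabla U+\operatorname{div}q=0. \tag{1.4}
$$

- **Changing the profile.** A weak wave amplified by a shear flow and then damped again leaves a net change of third order in its amplitude. We realize this cycle with a force of fourth order. Iteration shows that the profile of a shear flow can be changed freely at fixed energy. Applied at the scale $1/\lambda$, this lets us replace $W$ by any profile with the same intensity.

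- **A balance that retains the cubic term.** Take a profile with bounded stress and with flux $\delta^{-1}q$, and let it act for a time $\delta$. By (1.4), the mean flow changes by $O(\delta)$, while $\rho$ is displaced by $-\operatorname{div}q$. Energy can therefore be moved along the level sets of $\phi$ almost instantly.

- **Saturation by transport.** This does not move energy across level sets. However, the phase can be redefined wherever $\rho=0$. By emptying a region, changing the phase there and refilling it, we reach every wave with the same total energy.

- **From accessibility to transfer.** A wave of small energy now acts as an arbitrary small stress on $U$. We use it to slow the mean flow down to a rigid motion, returning to a standard wave after each short step. A stress that acts where the strain is largest keeps the mean flow regular, also when $d=3$. Time reversal completes the transfer.

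### 1.5. Outline of the paper

Section 2 introduces the cost and the waves, and Section 3 studies the mean flow. Section 4 states the accessibility theorem and deduces Theorem 1.1 from it. Accessibility is then proved through the asymptotic limits of Section 5, the saturation result of Section 6, and the constructions of Section 7. Section 8 contains consequences and open problems.

## 2. Functional framework

Lebesgue measure on $M$ and on every torus is normalized to have mass one. Let $\Pi$ be the orthogonal projection of $L^2$ onto $H$, and set $B(u)=\Pi(u\cdot\nabla u)$.

A *path* is a smooth function $u$ on $[0,T]\times\overline M$ with $u(t)\in H$ for all $t$. It solves (1.1) with $f=\partial_tu+B(u)$, and its *cost* is $\int_0^T\|f\|\,dt$. Let $c(u_0,u_1)$ be the infimum of the costs of paths from $u_0$ to $u_1$, with $T$ free.

**Lemma 2.1.** *For smooth $u,v,w\in H$,*

$$
c(u,v)\le\|u-v\|,\qquad c(u,w)\le c(u,v)+c(v,w),\qquad c(u,v)=c(-v,-u). \tag{2.1}
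$$

*Proof.* For the first inequality, traverse the segment from $u$ to $v$ in a time tending to zero. Next, a change of time with bounded derivative, equal to the identity outside a set of measure $\delta$, makes a path constant near its endpoints and changes its cost by $O(\delta)$. Paths can therefore be concatenated, which gives the second inequality. The identity follows by replacing a path $z(t)$ with $-z(T-t)$. ∎

Thus $c$ is 1-Lipschitz in each argument. We extend it to $H\times H$ by continuity, and to arbitrary $L^2$ fields by $c(u,v)=c(\Pi u,\Pi v)$. The relations (2.1) remain valid.

A *phase* is a smooth map $\phi$ from an open subset of $M$ to $\mathbb T$ such that $\nabla\phi$ does not vanish. Real functions are regarded as phases modulo $2\pi$. We denote by $\pi_\phi$ the orthogonal projection onto $(\nabla\phi)^\perp$, and call a vector *tangent* if it lies in this hyperplane.

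A *profile* for $\phi$ is a function $W(x,\theta)$, continuous in $x$ with values in $C^\infty(\mathbb T;\mathbb R^d)$ and compactly supported in the domain of $\phi$, such that

$$
\langle W\rangle=0,\qquad W\cdot\nabla\phi=0 .
$$

Here $\langle\cdot\rangle$ is the mean in $\theta$. The intensity $\rho$, stress $R$ and flux $q$ of $W$ are defined as in Section 1.4. The operators $\nabla$ and $\operatorname{div}$ act on $W$ at fixed $\theta$, and $\partial_\theta^{-1}$ is the primitive with zero mean.

For $\lambda\in\mathbb N$, set $W_\lambda(x)=W(x,\lambda\phi(x))$. Approximation by trigonometric polynomials in $\theta$ and non-stationary phase give

$$
\lim_{\lambda\to\infty}\|W_\lambda\|=\|W\|_{L^2(M\times\mathbb T)}. \tag{2.2}
$$

This holds for every continuous function compactly supported in the domain of $\phi$.

A *wave* is a pair $(\phi,\rho)$, where $\rho\ge0$ is continuous and compactly supported in the domain of $\phi$. Its *standard profile* is

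$$
W=\Big(\frac{2\rho}{d-1}\Big)^{1/2}\sum_{j=1}^d\cos(j\theta)\,\pi_\phi e_j ,
$$

which has intensity $\rho$. A *state* is a triple $\Sigma=(U,\phi,\rho)$ with $U\in H$ smooth. Using the standard profile, we put

$$
\Sigma_\lambda=U+W_\lambda,\qquad c_\infty(\Sigma,\Sigma')=\limsup_{\lambda\to\infty}c(\Sigma_\lambda,\Sigma'_\lambda).
$$

A smooth element of $H$ is regarded as a state with $\rho=0$. The function $c_\infty$ satisfies the triangle inequality, and (2.2) gives

$$
c_\infty\big((U,\phi,\rho),(U',\phi,\rho')\big)\le\|U-U'\|+\|\sqrt\rho-\sqrt{\rho'}\| . \tag{2.3}
$$

## 3. Mean flows driven by a small stress

For $\varphi\in H$, set $J(\varphi)=\|S\varphi\|_{L^\infty}\in[0,\infty]$, with the Frobenius norm on matrices. Korn's inequality and the usual compactness argument give

$$
\|\varphi\|_{W^{1,4}}\le C\big(J(\varphi)+\|\varphi\|\big),\qquad \|\varphi-P\varphi\|\le C_1J(\varphi). \tag{3.1}
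$$

Let $\mathcal K$ be the closure in $H$ of the fields $\Pi\operatorname{div}\sigma$, where $\sigma\in C_c^\infty(M)$ is a symmetric tensor with $\int|\sigma|\le1$. This set is convex and symmetric, and its support function is $J$. By the Hahn–Banach theorem,

$$
\zeta\in\mathcal K\iff(\zeta,\varphi)\le1\ \text{ whenever }J(\varphi)\le1. \tag{3.2}
$$

**Proposition 3.1.** *Let $u_0\in H$ be smooth and let $\kappa,\delta>0$. There is a path $U$ on some interval $[0,T]$ such that*

$$
\|U(0)-u_0\|\le\sqrt{2\kappa J(u_0)}+\delta,\qquad \|U(T)-Pu_0\|\le\delta,\qquad \sup_t\|U(t)\|\le\|u_0\|+\delta,
$$

$$
\int_0^T\operatorname{dist}\big(\partial_tU+B(U),\kappa\mathcal K\big)\,dt\le\delta .
$$

*Proof.* *Step 1. Galerkin approximation.* Choose increasing finite-dimensional subspaces $H_N\subset\{J<\infty\}$ that contain $H_r$ and $u_0$, and such that $\{J\le1\}\cap\bigcup_NH_N$ is $L^2$-dense in $\{J\le1\}$. Let $\Pi_N$ be the orthogonal projection onto $H_N$, and let $J_N$ be the restriction of $J$ to $H_N$.

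Let $U_N^0$ minimize $\frac12\|U-u_0\|^2+\kappa J(U)$ over $H_N$. Then $u_0-U_N^0\in\kappa\,\partial J_N(U_N^0)$, and

$$
\|U_N^0-u_0\|^2\le2\kappa J(u_0),\quad J(U_N^0)\le J(u_0),\quad \|U_N^0\|\le\|u_0\|,\quad PU_N^0=Pu_0 .
$$

We use the following classical result [Bre73, Chapter III]. If $j$ is a finite convex function on a Euclidean space and $G$ is Lipschitz, then $y'+G(y)+\partial j(y)\ni0$, $y(0)=y_0$, has a unique locally Lipschitz solution. Moreover, $|y'(0^+)|\le|G(y_0)+\zeta|$ for every $\zeta\in\partial j(y_0)$.

After truncating $B$ outside a large ball, we obtain a solution of

$$
\partial_tU_N+\Pi_NB(U_N)+\kappa\zeta_N=0,\qquad \zeta_N\in\partial J_N(U_N),\qquad U_N(0)=U_N^0 .
$$

Since $J_N$ is a seminorm, $(\zeta_N,U_N)=J(U_N)$ and $(\zeta_N,\varphi)\le J(\varphi)$ for all $\varphi\in H_N$. Hence $PU_N$ is constant and

$$
\frac12\frac d{dt}\|U_N\|^2=-\kappa J(U_N). \tag{3.3}
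$$

In particular, the truncation is never active and $\int_0^\infty J(U_N)\,dt\le\|u_0\|^2/2\kappa$. By (3.1) and (3.3), $U_N(T)=Pu_0$ for $T=C_1\|u_0\|/\kappa+1$.

*Step 2. Passage to the limit.* We have $|(B(U)-B(V),U-V)|\le J(U)\|U-V\|^2$. Apply this to $U_N(\cdot+h)$ and $U_N$, and use the monotonicity of $\partial J_N$ and Grönwall's inequality. Letting $h\to0$ gives

$$
\|\partial_tU_N(t)\|\le e^{\|u_0\|^2/2\kappa}\big(\|B(U_N^0)\|+\|u_0-U_N^0\|\big).
$$

The right-hand side is bounded independently of $N$, by (3.1) and the embedding $W^{1,4}\subset L^\infty$. Then (3.3) bounds $J(U_N)$ uniformly in $t$ and $N$.

Thus $U_N$ is bounded in $W^{1,\infty}(0,T;H)\cap L^\infty(0,T;W^{1,4})$. Along a subsequence it converges uniformly on $[0,T]\times\overline M$ to some $V$ in this space, and $B(U_N)\rightharpoonup B(V)$. The inequalities $|(\partial_tU_N+B(U_N),\varphi)|\le\kappa J(\varphi)$ pass to the limit for $\varphi\in\bigcup_NH_N$. By density and (3.2),

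$$
\partial_tV+B(V)\in\kappa\mathcal K\quad\text{for almost every }t .
$$

*Step 3. Smoothing.* Extend $V$ by its endpoint values and mollify it in time. Then approximate the result by polynomials in $t$ with smooth coefficients in $H$. This is possible because $\Pi$ is bounded on $W^{1,4}$ and preserves smoothness. We obtain paths converging to $V$ in $W^{1,1}(0,T;H)\cap L^2(0,T;W^{1,4})$. Along them, $\partial_tU+B(U)$ converges in $L^1(0,T;H)$, and the result follows. ∎

## 4. From the mean flow to the transfer of states

The following theorem contains the control-theoretic part of the argument. Its proof occupies Sections 5–7.

**Theorem 4.1 (Accessibility).** *Let $U\in H$ be smooth.*

*(a) If $W$ and $W'$ are profiles for the same phase and have the same intensity, then $c(U+W_\lambda,U+W'_\lambda)\to0$.*

*(b) If $\int\rho=\int\rho'$, then $c_\infty((U,\phi,\rho),(U,\phi',\rho'))=0$.*

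*(c) For $E>\|U\|^2$, let $[U]_E$ denote any state with mean flow $U$ and $\int\rho=E-\|U\|^2$. There is a constant $C_0=C_0(d)$ such that, if $\sigma\in C_c^\infty(M)$ is symmetric and $\|U\|^2+C_0\int|\sigma|<E$, then*

$$
c_\infty\Big([U]_E,\big[U-\tau\big(B(U)+\Pi\operatorname{div}\sigma\big)\big]_E\Big)=O(\tau^2)\qquad\text{as }\tau\downarrow0 .
$$

By (b), the choice of the wave in $[U]_E$ does not affect $c_\infty$.

*Proof of Theorem 1.1.* *Step 1. Storing the energy in a wave.* Fix $\eta>0$, put $E=\|u_0\|^2+2\eta$, and define

$$
\mathcal V(U)=c_\infty(u_0,[U]_E).
$$

By (2.3), $\mathcal V(u_0)\le\sqrt{2\eta}$. Choosing all intensities proportional to a fixed one, we also see that $\mathcal V$ is Lipschitz for the $L^2$ norm on $\{\|U\|^2\le E-\eta\}$. Let $L$ be its Lipschitz constant.

Take $\kappa<\eta/C_0$ and $\delta$ small, and let $U$ be the path given by Proposition 3.1. The function $t\mapsto\mathcal V(U(t))$ is Lipschitz. By Theorem 4.1(c), its upper right derivative is at most

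$$
L\operatorname{dist}\big(\partial_tU+B(U),\kappa\mathcal K\big).
$$

Integrating, we obtain

$$
\mathcal V(Pu_0)\le\sqrt{2\eta}+L\big(\sqrt{2\kappa J(u_0)}+3\delta\big).
$$

Letting $\delta,\kappa\to0$ gives $\mathcal V(Pu_0)\le\sqrt{2\eta}$.

*Step 2. Time reversal.* Set $X=Pu_0=Pu_1$, and let $W$ be the standard profile of a wave with $\int\rho=E-\|X\|^2$. Apply Step 1 to $u_0$ and to $-u_1$, and use the last relation in (2.1). This gives

$$
\limsup_\lambda c(u_0,X+W_\lambda)\le\sqrt{2\eta},\qquad \limsup_\lambda c(X-W_\lambda,u_1)\le\sqrt{2\eta}.
$$

By Theorem 4.1(a), $c(X+W_\lambda,X-W_\lambda)\to0$. Hence $c(u_0,u_1)\le2\sqrt{2\eta}$. Since $\eta$ is arbitrary, $c(u_0,u_1)=0$.

*Step 3. The general formula.* By (1.2), the curve $t\mapsto(Pu,\|u-Pu\|)$ has speed at most $\|f\|$. Thus (1.3) is a lower bound.

Conversely, write $u_0=Pu_0+\|u_0-Pu_0\|w$, with $w$ a smooth unit vector of $H$ orthogonal to $H_r$. The field $Pu_1+\|u_1-Pu_1\|w$ is at distance (1.3) from $u_0$, and it has the same energy and momenta as $u_1$. Lemma 2.1 and Step 2 conclude the proof. ∎

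## 5. High-frequency asymptotic limits

### 5.1. First asymptotic limit

Let $U$ be a path on $[t_0,t_1]$, and write $D_t=\partial_t+U\cdot\nabla$. Let $\phi(t)$ and $W(t)$ be phases and profiles that are smooth in all variables, with $W$ compactly supported and $D_t\phi=0$. Define

$$
\begin{aligned}
\nu&=-\partial_\theta^{-1}\operatorname{div}W,\\
F&=\partial_tU+B(U)+\Pi\operatorname{div}R,\\
G&=\pi_\phi\big(D_tW+W\cdot\nabla U+W\cdot\nabla W+\nu\,\partial_\theta W-\operatorname{div}R\big).
\end{aligned} \tag{5.1}
$$

Integration by parts in $\theta$ gives $\langle W\cdot\nabla W+\nu\partial_\theta W\rangle=\operatorname{div}R$. Hence $G$ is a profile. In the same way,

$$
2\langle W\cdot G\rangle=N:=D_t\rho+2R:\nabla U+\operatorname{div}q. \tag{5.2}
$$

**Proposition 5.1.** *In this setting,*

$$
\limsup_{\lambda\to\infty}c\big(U(t_0)+W_\lambda(t_0),\,U(t_1)+W_\lambda(t_1)\big)\le\int_{t_0}^{t_1}\big(\|F\|+\|G\|_{L^2(M\times\mathbb T)}\big)\,dt .
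$$

*Proof.* Put $\xi=\nabla\phi/|\nabla\phi|^2$ and $Z=\partial_\theta^{-1}W$. Define $A^{ij}=Z^i\xi^j-\xi^iZ^j$ and, with summation over repeated indices,

$$
w^i=\lambda^{-1}\partial_j(A^{ij}_\lambda)=W^i_\lambda+\lambda^{-1}(W_1^i)_\lambda,\qquad W_1^i=\partial_jA^{ij}.
$$

Since $A$ is antisymmetric and compactly supported, $U+w$ is a path. Also $A^{ij}\partial_i\phi=-Z^j$, so that $W_1\cdot\nabla\phi=-\operatorname{div}Z=\nu$.

In $\partial_t(U+w)+(U+w)\cdot\nabla(U+w)$, the term of order $\lambda$ contains the factor $D_t\phi+W\cdot\nabla\phi=0$. What remains is

$$
\partial_tU+U\cdot\nabla U+\operatorname{div}R+\widetilde G_\lambda+O(\lambda^{-1}),
$$

where $\widetilde G$ is the expression in parentheses in (5.1). The normal part of $\widetilde G_\lambda$ differs by $O(\lambda^{-1})$ from the gradient of $\lambda^{-1}(\partial_\theta^{-1}\widetilde G\cdot\xi)_\lambda$. Applying $\Pi$ and using (2.2) proves the result. ∎

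### 5.2. Second asymptotic limit

We identify a function $v\in L^2(\mathbb T;\mathbb R^{d-1})$ with the *shear flow* $(v(x_d),0)$ on $\mathbb T^d$. Smooth shear flows are steady solutions. The next result reproduces transfers between them inside a wave.

**Proposition 5.2.** *Let $U\in H$, and let $W,W'$ be profiles for the same phase $\phi$. Assume that the cost on $\mathbb T^d$ vanishes for every pair of shear flows of the form*

$$
\big(\mu O^TW(x,\cdot),\ \mu O^TW'(x,\cdot+\theta_0)\big), \tag{5.3}
$$

*where $\mu=|\nabla\phi(x)|$, $O$ is orthogonal, $\mu Oe_d=\nabla\phi(x)$, and $\theta_0\in\mathbb T$. Then $c(U+W_\lambda,U+W'_\lambda)\to0$.*

*Proof.* By continuity, we may assume that $U$ is smooth. Let $K$ be the union of the spatial supports of $W$ and $W'$, and fix $\varepsilon>0$.

*Step 1. Finitely many model transfers.* For $x\in K$, the pairs (5.3) form a compact subset of $L^2\times L^2$. Choose among them an $\varepsilon$-net $(v_i,v_i')$, $1\le i\le n$. Choose paths $z_i$ on $\mathbb T^d$ from $v_i$ to $v_i'$ of cost less than $\varepsilon/n$. By waiting at the steady endpoint, we may assume that all of them are defined on the same interval $[0,T]$. Write

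$$
\partial_tz_i+z_i\cdot\nabla z_i+\nabla p_i=f_i,\qquad z_i=\operatorname{div}A_i,
$$

with $A_i$ smooth, periodic and antisymmetric. This is possible because $z_i$ has zero mean.

*Step 2. Localization.* Consider the cubes $Q$ of a grid of small side $r$ that meet $K$. In each of them choose a point $x_Q\in K$ and corresponding $\mu_Q,O_Q$. Choose also a cutoff $\chi_Q\in C_c^\infty(Q;[0,1])$ that equals one outside a fraction $r$ of $Q$. Select $i=i(Q)$ so that $(v_i,v_i')$ is $\varepsilon$-close to the pair (5.3) with

$$
x=x_Q,\qquad \theta_0=T\,U(x_Q)\cdot\nabla\phi(x_Q).
$$

Let $X_Q(x)$ be the vector $\mu_QO_Q^Tx$ with its last component replaced by $\phi(x)$. On $Q$ we have $\nabla X_Q=\mu_QO_Q^T+O(r)$. For $0\le t\le T/\lambda$, define

$$
y_Q=\lambda\big(X_Q(x)-t\mu_QO_Q^TU(x_Q)\big),
$$

$$
u=U+\lambda^{-1}\sum_Q\operatorname{div}\Big(\chi_Q\,\mu_Q^{-2}\,O_QA_i(\lambda t,y_Q)O_Q^T\Big).
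$$

This is a path, and on $Q$,

$$
u=U+\chi_Q\mu_Q^{-1}O_Qz_i(\lambda t,y_Q)+O(r)+O_r(\lambda^{-1}).
$$

The constants in $O(r)$ depend on the model transfers, but not on $r$ or $\lambda$. By (2.2) and the choice of $\theta_0$, the endpoints of $u$ differ from $U+W_\lambda$ and $U+W'_\lambda$ by at most $C\varepsilon+o(1)$ in $L^2$. Here $o(1)$ refers to the limit $\lambda\to\infty$ followed by $r\to0$, and $C$ depends only on $\phi$ and $K$.

*Step 3. The cost.* Use the pressure $\sum_Q\chi_Q\mu_Q^{-2}p_i(\lambda t,y_Q)$. On $Q$, the force is

$$
\lambda\Big[\mu_Q^{-1}O_Q\big(\chi_Qf_i+(\chi_Q^2-\chi_Q)\,z_i\cdot\nabla z_i\big)(\lambda t,y_Q)+O(r)\Big]+O_r(1).
$$

For small $r$, the map $X_Q$ is a local diffeomorphism, so $y_Q$ equidistributes in $\mathbb T^d$ as $\lambda\to\infty$. Since the time interval has length $T/\lambda$, the cost is at most

$$
C\int_0^T\Big(\sum_Q|Q|\,\|f_{i(Q)}(t)\|^2\Big)^{1/2}dt+o(1)\le C\sum_{i=1}^n\int_0^T\|f_i\|\,dt+o(1)\le C\varepsilon+o(1).
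$$

As $\varepsilon$ is arbitrary, the proof is complete. ∎

## 6. Saturation for shear flows

In this section $M=\mathbb T^d$, and we write $x=(x',s)$ with $s=x_d$. The reflection $x'\mapsto-x'$ changes the sign of every shear flow. Together with (2.1), this shows that $c$ is symmetric on shear flows. Our aim is the following property.

$(\mathcal P_d)$ *Any two shear flows on $\mathbb T^d$ with zero mean and equal norm are joined at zero cost.*

We prove $(\mathcal P_2)$ here and $(\mathcal P_3)$ in Section 7.4.

**Lemma 6.1.** *Let $\ell\in\mathbb Q^{d-1}$ be a unit vector and let $I$ be an open interval. Let $v$ be a shear flow such that $v=v_*+\mathsf v\,\ell$ on $I$, where $v_*$ is constant, $\mathsf v\in C^\infty(I)$, and $b:=\mathsf v'$ does not vanish. If $g\in C_c^\infty(I)$ satisfies $\int g=\int g\,\mathsf v=0$, then*

$$
c(v,v+\alpha^3g\,\ell)=O(\alpha^4)\qquad\text{as }\alpha\downarrow0 .
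$$

*Proof.* The construction takes place in a compact interval $I'\subset I$ containing $\operatorname{supp}g$ in its interior. Its constants depend only on $g$ and $b|_{I'}$. By approximation, we may therefore assume that $v$ is smooth and has zero mean.

*Step 1. Reduced equations.* Choose $n\in\mathbb N^*$ with $n\ell\in\mathbb Z^{d-1}$. In Proposition 5.1, take

$$
U=v(s)+V(t,s)\ell,\qquad \phi=n\big(\ell\cdot x'-Y(t,s)\big),\qquad W=w(t,s,\theta)\,(Y_s\ell+e_d).
$$

Here $V$ and $w$ are supported in $I'$, $\int V\,ds=0$, $\langle w\rangle=0$, and $Y_t=\ell\cdot v+V$. Then $D_t\phi=0$ and $W\cdot\nabla\phi=0$.

Put $m=1+Y_s^2$ and $h=mw$. The vector $G$ is parallel to $Y_s\ell+e_d$. Substitution in (5.1) gives

$$
F=\Big(V_t+\partial_s\frac{Y_s\langle h^2\rangle}{m^2}\Big)\ell,\qquad |G|=m^{-1/2}\big|h_t+\mathcal N(m,h/m)\big|, \tag{6.1}
$$

where $\nu=-\partial_\theta^{-1}w_s$ and

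$$
\mathcal N(m,w)=m\big(ww_s+\nu w_\theta-\partial_s\langle w^2\rangle\big)+\tfrac12m_s\big(w^2-\langle w^2\rangle\big).
$$

This expression is linear in $m$ and quadratic in $w$. Integration by parts in $\theta$ yields

$$
\langle\mathcal N\rangle=0,\qquad 2\langle w\,\mathcal N\rangle=\partial_s\big(m\langle w^3\rangle\big). \tag{6.2}
$$

*Step 2. Expansion.* Let $\mathcal S_j$ be the class of smooth functions on $\mathbb R\times I'\times\mathbb T$ all of whose derivatives in $(s,\theta)$ are $O((1+|t|)^{-j})$, uniformly in $\alpha$. Set $m_0=1+t^2b^2$. Then $m_0\in\mathcal S_{-2}$ and $1/m_0\in\mathcal S_2$.

Let $h_1(s,\theta)$ be a smooth function with $\langle h_1\rangle=0$ and support in the interior of $I'$, to be chosen in Step 3. Define $h_2$ and $h_3$, both vanishing at $t=0$, by

$$
\partial_th_2=-\mathcal N(m_0,h_1/m_0),\qquad \partial_th_3=-D_w\mathcal N(m_0,h_1/m_0)[h_2/m_0].
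$$

The right-hand sides belong to $\mathcal S_2$, so $h_2,h_3\in\mathcal S_0$. Next set

$$
\sigma_2=\frac{tb\,\langle h_1^2\rangle}{m_0^2},\qquad \sigma_3=\frac{2tb\,\langle h_1h_2\rangle}{m_0^2},\qquad V_j=-\int_{-\infty}^t\partial_s\sigma_j\,dt' .
$$

We have $\sigma_j\in\mathcal S_3$ and $V_j\in\mathcal S_0$. Finally, take

$$
h=\alpha h_1+\alpha^2h_2+\alpha^3h_3,\qquad V=\alpha^2V_2+\alpha^3V_3,\qquad Y=t\,\ell\cdot v+\int_0^tV\,dt' .
$$

On $I'$, we have $Y_s-tb\in\alpha^2\mathcal S_{-1}$, and hence $m/m_0-1\in\alpha^2\mathcal S_0$. The terms of order at most three in (6.1) cancel by construction. Therefore

$$
F\in\alpha^4\mathcal S_3,\qquad h_t+\mathcal N(m,h/m)\in\alpha^4\mathcal S_2 .
$$

In particular, $\int_{\mathbb R}(\|F\|+\|G\|)\,dt=O(\alpha^4)$.

As $t\to\pm\infty$, $W$ tends to zero and $V$ has limits, with $V(-\infty)=0$. Since $\sigma_2$ is odd in $t$, we have $V_2(+\infty)=0$. Applying Proposition 5.1 on $[-K,K]$ and letting $K\to\infty$, we obtain

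$$
c\big(v,\,v+\alpha^3V_3(+\infty)\,\ell\big)=O(\alpha^4).
$$

*Step 3. The displacement.* Put $\Theta=\langle h_1^3\rangle$. By (6.2),

$$
2\,\partial_t\langle h_1h_2\rangle=-m_0\,\partial_s(\Theta/m_0^2).
$$

Also $tb/m_0^2=-\frac1{2b}\partial_t(1/m_0)$. An integration by parts in time gives

$$
\int_{\mathbb R}\sigma_3\,dt=-\frac1{2b}\,\partial_s\int_{\mathbb R}\frac{\Theta}{m_0^2}\,dt=-\frac1b\,\partial_s\Big(\frac{\pi\Theta}{4|b|}\Big).
$$

Since $\int g=0$, there is $\gamma\in C_c^\infty(I)$ with $\gamma'=g$. Since $\int\gamma b=-\int g\,\mathsf v=0$, there is $\beta\in C_c^\infty(I)$ with $\beta'=b\gamma$. Choose $\Theta=4|b|\beta/\pi$. Then $V_3(+\infty)=(\beta'/b)'=g$.

This third moment is realized by

$$
h_1=\chi\cos\theta+\tfrac43\Theta\cos2\theta,
$$

where $\chi$ is a cutoff supported in the interior of $I'$ and equal to one on $\operatorname{supp}\Theta$. ∎

**Proposition 6.2.** *Let $v,\tilde v$ be shear flows that agree outside an interval $I\subset(0,2\pi)$. Assume that on $I$ they take values in the same affine line, and that*

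$$
\int_Iv=\int_I\tilde v,\qquad \int_I|v|^2=\int_I|\tilde v|^2 .
$$

*Then $c(v,\tilde v)=0$. In particular, $(\mathcal P_2)$ holds.*

*Proof.* By continuity, we may assume that the line has a rational unit direction $\ell$. We describe the flows by their scalar coordinate along this line, and write $\sim$ for zero cost. The values outside $I$ are arbitrary, so each step below can also be applied to subintervals.

*Step 1. Monotone functions of the same type.* Suppose first that $\mathsf v_0,\mathsf v_1$ are smooth on $\overline I$, with positive derivatives, the same mean and the same variance. Interpolate linearly between them and rescale about the mean. This gives a smooth family $\mathsf v_r$, $0\le r\le1$, with the same properties.

The derivative $\partial_r\mathsf v_r$ is orthogonal in $L^2(I)$ to $1$ and to $\mathsf v_r$. It is therefore an $L^2$ limit of functions $g$ allowed in Lemma 6.1. That lemma and (2.1) give

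$$
c(\mathsf v_r,\mathsf v_{r+\delta})=o(\delta)\qquad\text{as }\delta\downarrow0 .
$$

The Lipschitz function $r\mapsto c(\mathsf v_0,\mathsf v_r)$ thus has zero right derivative, and $\mathsf v_0\sim\mathsf v_1$. By density, all nondecreasing functions with given mean and variance are equivalent. The same holds for nonincreasing functions.

We shall use the following consequence. A monotone function with mean $a$ is equivalent to a monotone function of the same type with values at most $a+\delta$, for any $\delta>0$. It is also equivalent to one with values at least $a-\delta$. In both cases, use a two-valued function whose extreme value is taken on a short interval at one end.

*Step 2. Reversing the type.* Fix a mean $a$ and a variance $k^2$, with $k>0$. Divide $I$ into consecutive intervals $I_-,I_0,I_+$, where $I_0$ is central and has relative length $\delta^4$. Let $w^\pm$ be equal to

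$$
a\mp\delta\ \text{ on }I_-,\qquad a+k\delta^{-2}\ \text{ on }I_0,\qquad a\pm\delta\ \text{ on }I_+ .
$$

On $I_-\cup I_0$, the function $w^+$ is nondecreasing, and its mean is less than $a$ for small $\delta$. Replace it there by a nondecreasing function with values at most $a+\delta$. This shows that $w^+$ is equivalent to a function that is nondecreasing on all of $I$. The same argument on $I_0\cup I_+$ shows that $w^-$ is equivalent to a nonincreasing function.

We have $\|w^+-w^-\|\le2\delta$, and the means and variances tend to $a$ and $k^2$. By Step 1 and continuity, the increasing and decreasing affine functions with mean $a$ and variance $k^2$ are equivalent.

*Step 3. General functions.* Consider a step function in which each value differs from the mean over the preceding steps. Such functions are dense in $L^2(I)$.

Suppose that the first $j$ steps have been replaced by a monotone function, with mean $a_j$. If the next value exceeds $a_j$, use Steps 1 and 2 to make this function nondecreasing and smaller than the next value. Otherwise, make it nonincreasing and larger than the next value. In either case, we obtain a monotone function on the first $j+1$ steps.

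By induction and continuity, every function is equivalent to the nondecreasing affine function with the same mean and variance. ∎

## 7. Accessibility

In Sections 7.1–7.3 we prove Theorem 4.1 in dimension $d$, assuming $(\mathcal P_d)$. Section 7.4 then deduces $(\mathcal P_3)$ from the two-dimensional result.

Under $(\mathcal P_d)$, part (a) of Theorem 4.1 follows directly from Proposition 5.2. We use it freely from now on.

### 7.1. Following the averaged equations

**Lemma 7.1.** *Let $U,\phi,W$ be as in Section 5.1. Assume that $W=\chi\widetilde W$, where $\chi$ is smooth and compactly supported, $D_t\chi=0$, and $\widetilde W$ is smooth with $\langle|\widetilde W|^2\rangle>0$ near $\operatorname{supp}\chi$. Then the states $\Sigma(t)=(U(t),\phi(t),\rho(t))$ satisfy*

$$
c_\infty(\Sigma(t_0),\Sigma(t_1))\le\int_{t_0}^{t_1}\Big(\|F\|+\Big\|\frac{N}{2\sqrt\rho}\Big\|\Big)\,dt ,
$$

*where the quotient is zero on $\{\rho=0\}$.*

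*Proof.* By (5.1), $G=\chi\widetilde G$ with $\widetilde G$ smooth. Divide $[t_0,t_1]$ into intervals of length $\tau$. On each interval $[t_*,t_*+\tau]$, use the profile

$$
W^*(t)=W(t)-(t-t_*)G(t).
$$

The added term cancels $G$ at $t=t_*$. The residuals (5.1) of $W^*$ are thus $F+O(\tau)$ and $O(\tau)$. By Proposition 5.1, this interval costs at most $\int\|F\|\,dt+O(\tau^2)$.

At its end, (5.2) and the positivity of $\langle|\widetilde W|^2\rangle$ give

$$
\big|\langle|W^*|^2\rangle^{1/2}-\sqrt\rho\,\big|=\tau\frac{|N|}{2\sqrt\rho}+O(\tau^2).
$$

By Theorem 4.1(a) and (2.3), we can return to the state $\Sigma(t_*+\tau)$ at a cost bounded by the $L^2$ norm of this quantity. All error terms are uniform in $t_*$. Summing and letting $\tau\to0$ proves the lemma. ∎

The bound involves the flux only through $N$. This allows us to use arbitrarily large fluxes.

### 7.2. Displacements of the energy

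Fix a smooth $U\in H$, and let $\Phi_t$ be its flow, which preserves volume. For a wave $\mathsf w=(\phi,\rho)$, define

$$
\mathsf w_t=(\phi\circ\Phi_{-t},\ \rho\circ\Phi_{-t}).
$$

We write $\mathsf w\approx\mathsf w'$ if

$$
c_\infty\big((U,\mathsf w_t),(U,\mathsf w'_{t'})\big)\to0\qquad\text{as }t,t'\to0\text{ with }t<t' .
$$

This relation is transitive, as one sees by inserting the time $(t+t')/2$. By (2.3), it is also closed under $L^1$ limits of the two intensities, the phases being fixed.

**Lemma 7.2.** *Let $\rho_0,\rho_1\ge0$ and a tangent field $q_0$ be smooth and compactly supported in the domain of $\phi$. If $\rho_1=\rho_0-\operatorname{div}q_0$, then $(\phi,\rho_0)\approx(\phi,\rho_1)$.*

*Proof.* *Step 1. Profiles with prescribed flux.* Fix $d$ disjoint arcs in $\mathbb T$, and let $\beta_0>0$. In the $j$-th arc, choose smooth functions $g^\pm$ with disjoint supports, zero mean, unit $L^2$ norm, and third moments $\pm2\beta_0$. They exist because a narrow peak of unit norm has a large third moment.

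The function $\cos\omega\,g^++\sin\omega\,g^-$ has third moment $2\beta_0(\cos^3\omega-\sin^3\omega)$, whose derivative is negative on $(0,\pi/2)$. We thus obtain a smooth family $g_j(\theta;\beta)$, $|\beta|\le\beta_0$, with

$$
\langle g_j\rangle=0,\qquad \langle g_j^2\rangle=1,\qquad \langle g_j^3\rangle=\beta .
$$

For a smooth function $\tilde\rho>0$, consider

$$
\widetilde W=\Big(\frac{\tilde\rho}{d-1}\Big)^{1/2}\sum_{j=1}^dg_j(\theta;\beta_j)\,\pi_\phi e_j .
$$

Its intensity is $\tilde\rho$, its stress is $\tilde\rho\,\pi_\phi/(d-1)$, and its flux is

$$
\Big(\frac{\tilde\rho}{d-1}\Big)^{3/2}\sum_{j=1}^d\beta_j|\pi_\phi e_j|^2\pi_\phi e_j .
$$

The vectors $|\pi_\phi e_j|^2\pi_\phi e_j$ span the tangent hyperplane at every point. Hence, on a compact set, any smooth tangent flux is obtained from smooth coefficients $\beta_j$ and a large enough $\beta_0$. The stress does not depend on this choice.

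*Step 2. The small-time limit.* Choose a cutoff $\chi$ in the domain of $\phi$ that equals one near the supports of $\rho_0,\rho_1,q_0$. Fix $\varepsilon>0$ and put $\delta=t'-t$. At time $r\in[t,t']$, take the mean flow $U$, the phase $\phi\circ\Phi_{-r}$, the cutoff $\chi\circ\Phi_{-r}$, and

$$
\tilde\rho=\Big(\varepsilon+\rho_0+\frac{r-t}{\delta}(\rho_1-\rho_0)\Big)\circ\Phi_{-r}.
$$

By Step 1, we can prescribe the flux $q=\delta^{-1}(\Phi_r)_*q_0$, which is tangent. Since $\Phi_r$ preserves volume, $D_t\rho+\operatorname{div}q=0$. Hence $N=2R:\nabla U$.

Both $F$ and $N/\sqrt\rho$ are now bounded independently of $\delta$. Lemma 7.1 and (2.3) bound the total cost by $C_\varepsilon\delta+2\sqrt\varepsilon$. Let $\delta\to0$ and then $\varepsilon\to0$. ∎

Taking $q_0=0$ and using closedness, we see that $\approx$ is reflexive.

A *box* for $\phi$ is a compact set that is a rectangular parallelepiped in some local coordinates $(y_1,\dots,y_{d-1},\phi)$. The *distribution* of a density supported in a box is its push-forward by the last coordinate. We have two moves, both reversible.

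**(M)** If $\rho,\rho'\ge0$ are smooth, and $\rho-\rho'$ is supported in the interior of a box and has zero distribution, then $(\phi,\rho)\approx(\phi,\rho')$.

Indeed, integration in $y_1,\dots,y_{d-1}$ writes $\rho-\rho'$ as the divergence of a tangent field with compact support in the box. Lemma 7.2 then applies.

**(S)** If $\phi'=\pm\phi+\text{const}$ on each component of a neighborhood of $\operatorname{supp}\rho$, then $(\phi,\rho)\approx(\phi',\rho)$.

Only finitely many components meet the support. From any sequence $\lambda\to\infty$, extract a subsequence along which the products of $\lambda$ with the constants converge in $\mathbb T$. Along it, the two waves are asymptotically given by profiles for $\phi$ with the same intensity. Theorem 4.1(a) and reflexivity give the claim.

*Proof of Theorem 4.1(b).* Let $\mathsf w=(\phi,\rho)$ and $\mathsf w'=(\phi',\rho')$ satisfy $\int\rho=\int\rho'>0$; the case of zero mass is trivial. We first prove that $\mathsf w\approx\mathsf w'$.

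By closedness, we may assume that each intensity is smooth and supported in the interiors of finitely many disjoint boxes for its phase. We may also assume that all these boxes avoid a small Euclidean cube $Q_0$. Write $Q_0=[-l,l]^d$ in local coordinates, and equip it with the phase $x_d$.

*Step 1. Gathering the energy in $Q_0$.* Let $Q$ be one of the boxes of $\mathsf w$, and let $a$ be a value of $\phi$ in its interior. Take the central $y_1$-segment of $Q\cap\{\phi=a\}$ and the $x_1$-axis of $Q_0$. The complement of $Q_0$ and the boxes of $\mathsf w$ is connected. The two segments can therefore be joined into a smooth embedded arc $\Gamma$ that otherwise avoids all these sets.

Choose along $\Gamma$ a nowhere vanishing normal vector field $\xi$, equal to $\nabla\phi$ near $Q$ and to $\pm e_d$ near $Q_0$. The choice of sign makes this possible when $d=2$. In tubular coordinates, construct a function that vanishes on $\Gamma$ and has gradient $\xi$ there. Patch it with $\phi-a$ near $Q$ and with $\pm x_d$ near $Q_0$, using cutoffs along $\Gamma$.

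The resulting function $\psi$ still satisfies $\psi=0$ and $\nabla\psi=\xi$ on $\Gamma$. It is thus a phase near $Q\cup\Gamma\cup Q_0$, and a thin neighborhood of $\Gamma$ is a box for $\psi$. Keep the original phase near the other boxes.

There is consequently $\delta\in(0,l/10)$ with the following property. Any smooth portion of the intensity in $Q\cap\{|\phi-a|<\delta\}$ can be transferred to $Q_0\cap\{|x_d|<\delta\}$. To do this, use (S) to adopt the phase $\psi$. Use (M) in $Q$ to bring the portion close to $\Gamma$, and (M) in the tube to carry it to $Q_0$. Then use (S) to restore the original phases on the boxes.

By compactness and a partition of unity in the variable $\phi$, finitely many such transfers empty all the boxes. The same applies to $\mathsf w'$. Since the moves are reversible, it remains to compare two waves in $Q_0$ with phase $x_d$. Their distributions $\mu,\mu'$ are smooth, supported in $(-l/10,l/10)$, and have the same integral.

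*Step 2. Moving across level sets.* By (M), place the first wave in $\{x_1<-l/2\}$ and the second in $\{x_1>l/2\}$. Let $\zeta(x_1)\in[0,1]$ be smooth, equal to $0$ for $x_1\le-l/4$ and to $1$ for $x_1\ge l/4$.

For $|r|\le l/5$, move (S) allows us to adopt the phase $x_d+r\zeta(x_1)$. With this phase, (M) carries a portion with distribution $\tilde\mu$ from the left to the right. It arrives with distribution $\tilde\mu(\cdot+r)$ in the variable $x_d$.

Take $r_j=j/n$, $j\in\mathbb Z$, with $n$ large, and split $\mu$ into the portions

$$
\mu_j(s)=\mu(s)\,\frac{\mu'(s-r_j)}{\sum_i\mu'(s-r_i)} .
$$

Only those with $|r_j|\le l/5$ are nonzero. Transferring $\mu_j$ with the shift $r_j$, we reach the distribution

$$
\sum_j\mu_j(s+r_j)=\mu'(s)\,\frac{\sum_j\mu(s+r_j)}{\sum_j\mu'(s+r_j)} .
$$

The last quotient is a ratio of Riemann sums and tends uniformly to one. By (M), we therefore reach intensities that converge to the second wave. Closedness gives $\mathsf w\approx\mathsf w'$.

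*Step 3. Removing the drift.* Fix $\tau>0$, and apply the result just proved to $\mathsf w$ and $\mathsf w'_{-\tau}$. For $0<t<\tau$,

$$
c_\infty\big((U,\mathsf w),(U,\mathsf w')\big)\le c_\infty\big((U,\mathsf w),(U,\mathsf w'_{t-\tau})\big)+c_\infty\big((U,\mathsf w'_{t-\tau}),(U,\mathsf w')\big).
$$

The first term tends to zero as $t\downarrow0$. By reflexivity, the second tends to zero as $\tau\downarrow0$, uniformly in $t$. This proves (b). ∎

### 7.3. Displacements of the mean flow

*Proof of Theorem 4.1(c).* *Step 1. A rank-one stress.* Let $a$ be a unit vector orthogonal to some $k\in\mathbb Z^d\setminus\{0\}$. Let $\gamma=\chi^2\tilde\gamma$, where $\chi\in C_c^\infty(M)$, $\tilde\gamma>0$ is smooth, and $\int\gamma=E-\|U\|^2$. Set

$$
Z=-B(U)-\Pi\operatorname{div}(\gamma\,a\otimes a).
$$

We claim that

$$
c_\infty\big([U]_E,[U+\tau Z]_E\big)=O(\tau^2). \tag{7.1}
$$

Let $\Psi_t$ be the flow of the time-dependent field $U(t)=U+tZ$. For small $t$, define

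$$
\phi(t)=k\cdot\Psi_t^{-1},\qquad \rho(t)=(\gamma\circ\Psi_t^{-1})\,e^{-2t\,(a\otimes a):\nabla U},\qquad W=\sqrt{2\rho}\,\cos\theta\,\frac{\pi_\phi a}{|\pi_\phi a|}.
$$

We may take $\chi\ge0$, so that $W$ has the form required in Lemma 7.1. Here $q=0$, $F=O(t)$, and $N=O(t)\rho$. The lemma bounds the cost on $[0,\tau]$ by $O(\tau^2)$.

At $t=0$, the derivative of $\|U(t)\|^2$ is $2\int\gamma\,(a\otimes a):\nabla U$, and that of $\int\rho$ is its opposite. Hence

$$
\|U(\tau)\|^2+\int\rho(\tau)=E+O(\tau^2).
$$

Rescaling $\rho(\tau)$ costs $O(\tau^2)$, and part (b) gives (7.1). The constant is uniform when $U$, $\tilde\gamma$ and $1/\tilde\gamma$ range over bounded sets of smooth functions and $\chi$ is fixed.

*Step 2. A general stress.* Let $a_j$ be the unit vectors in the directions

$$
(1,0),\ (1,\pm2)\quad\text{if }d=2,\qquad (1,\pm1,0),\ (1,0,\pm1),\ (0,1,\pm1)\quad\text{if }d=3 .
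$$

The tensors $a_j\otimes a_j$ form a basis of the symmetric matrices, and the identity has positive coordinates in this basis. Choose a cutoff $\chi\ge0$ equal to one near $\operatorname{supp}\sigma$, and set

$$
\varpi=\chi^2\big(C\sqrt{|\sigma|^2+\varepsilon^2}+C'\big),\qquad C'\ge0 .
$$

If $C=C(d)$ is large enough, then

$$
\sigma+\varpi\,\mathrm{Id}=\sum_j\gamma_j\,a_j\otimes a_j,
$$

where each $\gamma_j$ is $\chi^2$ times a smooth positive function.

For a suitable $C_0(d)$, the hypothesis of (c) allows us to choose $\varepsilon>0$ and $C'$ so that $\sum_j\int\gamma_j=E-\|U\|^2$. Put

$$
\vartheta_j=\frac{\int\gamma_j}{E-\|U\|^2},\qquad\text{so that }\sum_j\vartheta_j=1 .
$$

Apply (7.1) successively with the data $(a_j,\gamma_j/\vartheta_j)$, for times $\vartheta_j\tau$. At each stage, multiply the intensity by the factor $1+O(\tau)$ required by the current mean flow.

The total cost is $O(\tau^2)$. Since $\Pi\nabla\varpi=0$, the final mean flow is

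$$
U-\tau\big(B(U)+\Pi\operatorname{div}\sigma\big)+O(\tau^2).
$$

The last error is removed by (2.3). ∎

Since $(\mathcal P_2)$ holds, Theorems 4.1 and 1.1 are now proved for $d=2$.

### 7.4. Proof of $(\mathcal P_3)$

*Step 1. Rotating a unidirectional flow.* Let $g\in C^\infty(\mathbb T)$ have zero mean, and let $\ell,\ell'\in\mathbb R^2$ be unit vectors. We show that

$$
c\big(g(x_3)\ell,\ g(x_3)\ell'\big)=0. \tag{7.2}
$$

By continuity, we may assume that $\ell,\ell'$ are rational and not parallel. Choose $n\in\mathbb N^*$ such that $k=n\ell$ and $k'=n\ell'$ belong to $\mathbb Z^2$.

A path $z$ on $\mathbb T^2$ gives a path on $\mathbb T^3$ with the same cost, namely

$$
(z_1\ell+z_2e_3)(nt,\,k\cdot x',\,nx_3).
$$

By Theorem 1.1 on $\mathbb T^2$ and Proposition 6.2, the fields $g(x_3)\ell$ and $g(k\cdot x')e_3$ are therefore joined at zero cost, in both directions. The same holds with $\ell',k'$.

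It remains to pass from $g(k\cdot x')e_3$ to $g(k'\cdot x')e_3$. Let $\zeta$ be smooth, odd and $2\pi$-periodic, with $\zeta(\theta)=\theta$ for $|\theta|\le\pi-\varepsilon$. Write $k'^\perp$ for the rotation of $k'$ by a right angle. The field

$$
\delta\,\zeta(k'\cdot x')\,k'^\perp+g\Big(k\cdot x'-\delta t\,(k\cdot k'^\perp)\,\zeta(k'\cdot x')\Big)e_3
$$

is an exact unforced solution. Stop it at $t=|\delta\,k\cdot k'^\perp|^{-1}$, and let $\delta\to0$ and then $\varepsilon\to0$. According to the sign of $\delta$, this joins $g(k\cdot x')e_3$ to $g((k\pm k')\cdot x')e_3$ at zero cost. We use it to replace $k$ by $k+k'$, and then $k+k'$ by $k'$. This proves (7.2).

*Step 2. Rotating one layer.* Let $v$ be a shear flow with $v=v_*+\mathsf v\,\ell$ on an interval $I$, where $\int_I\mathsf v=0$. Let $U$ be equal to $v_*$ on $I$ and to $v$ elsewhere. Choose $\chi\in C_c^\infty(I)$ with $\int_I\chi^2=2\int_I\mathsf v^2$.

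By Proposition 6.2 and continuity,

$$
c\big(v,\ U+\chi(x_3)\cos(\lambda x_3)\,\ell\big)\to0 .
$$

Apply Proposition 5.2 with $\phi=x_3$, $W=\chi\cos\theta\,\ell$ and $W'=\chi\cos\theta\,\ell'$. Its hypothesis follows from (7.2) and Proposition 6.2. A further application of Proposition 6.2 shows that $v$ can be replaced on $I$ by $v_*+\mathsf v\,\ell'$ at zero cost.

*Step 3. Conclusion.* Consider a shear flow that is a step function. Suppose that its first $j$ steps have been replaced by a function with values in a line. By Step 2, rotate this line about the mean of the function until it passes through the next value. The first $j+1$ steps then take values in a line.

By induction and one more rotation, the flow is equivalent to one parallel to $e_1$, with the same mean and norm. Proposition 6.2 and density give $(\mathcal P_3)$. This completes the proofs of Theorems 4.1 and 1.1. ∎

## 8. Further results, remarks and open problems

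### 8.1. Global smooth solutions

**Corollary 8.1.** *Let $d=3$ and $H_r=\{0\}$, for instance $M=\mathbb T^3$. For every smooth $u_0\in H$ and every $\varepsilon>0$, there is a smooth force $f$, vanishing for large $t$, such that $\int_0^\infty\|f\|\,dt<\varepsilon$ and (1.1) has a global smooth solution with $u(0)=u_0$.*

*Proof.* By [Gav19], there is a nonzero smooth steady Euler flow in $\mathbb R^3$ with compact support. Rescale it so that it is supported in a ball of $M$ and has norm $\|u_0\|$. Use it as the target in Theorem 1.1. As in Lemma 2.1, make the path constant near its endpoint, and then extend it as a steady solution. ∎

### 8.2. First integrals

**Corollary 8.2.** *Let $\mathcal I:H\to\mathbb R$ be Lipschitz on bounded sets and nonincreasing along every smooth unforced solution. Then $\mathcal I(u)$ depends only on $\|u\|$ and $Pu$.*

*Proof.* Let $u$ be a path with force $f$. Smooth data give smooth solutions for a short time [Tem75]. The field $u(t+\tau)$ differs from the unforced solution starting at $u(t)$ by $\tau f(t)+O(\tau^2)$. Hence

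$$
\mathcal I(u(T))\le\mathcal I(u(0))+L\int_0^T\|f\|\,dt,
$$

where $L$ is the Lipschitz constant on the ball of radius $\|u(0)\|+\int\|f\|\,dt$. Theorem 1.1, applied in both directions, proves the claim for smooth fields. The general case follows by density. ∎

### 8.3. An open problem: stronger norms for the force

When $d=2$, Theorem 1.1 fails if $L^1_tL^2_x$ is replaced by $L^1_tH^1_x$, since the enstrophy then changes little. We do not know whether it holds in $L^1_tH^s_x$ for some $s>0$.

Our force also contains short impulses, which come from Lemma 2.1 and Proposition 5.2. Removing them would require a quantitative form of Section 6, and would bear on the following question.

> *Can the force in Theorem 1.1 be chosen small in $L^\infty_tL^2_x$ as well?*
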